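\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Qur}{\breve{\mathbb{Q}}_p}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1.}}
\DeclareMathOperator{\Frac}{Frac}

\title{$p$-adic entire curves of small order on varieties of general type}
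\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the $p$-adic Green--Griffiths conjecture, in every dimension, for entire curves of small order. More precisely, let $X$ be a smooth projective variety of general type over $\Cp$. We find $\rho>0$ such that no analytic map $\A^1\to X$ of lower order less than $\rho$ is Zariski dense. Nothing is assumed about $p$, the reduction of $X$, or the field generated by the Taylor coefficients of the map. Combined with the geometric Lang conjecture, this places all entire curves of order zero in one proper closed subset. The main tool is a Schwarz lemma, proved with $B_{\mathrm{dR}}^+$-valued points, which allows the field of definition of a disc to have exponentially large degree. Curves of large order are not treated.
\end{abstract}

\section{Introduction}
This paper concerns the $p$-adic form of the following conjecture (\cite{GG}, \cite{Lang}).

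\begin{conjecture*}[Green--Griffiths--Lang]
The entire curves on a projective variety of general type lie in a proper closed subset.
\end{conjecture*}

Over $\mathbb{C}$, the conjecture was just proved for surfaces by Guo--Hou--Xie (\cite{GHX}), and it is open in higher dimension. Its algebraic counterpart was recently announced in all dimensions (\cite[Theorem 14.1]{OAI}; we quote the form given in \cite[Theorem 3.4]{stable}).

\begin{theorem*}[Geometric Lang]
A smooth projective complex variety of general type has a proper closed subset containing every positive-dimensional subvariety which is not of general type.
\end{theorem*}

Let $X\subset\PP^N$ be a projective variety over $\Cp$. An \emph{entire curve} is a non-constant analytic map $f:\A^1\to X$. Write it as a tuple of entire functions without common zeros, and let $T_f(r)$ be the logarithm of their maximum modulus on $|z|\le r$. The \emph{lower order} of $f$ is
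\[\liminf_{r\to\infty}\frac{\log T_f(r)}{\log r}.\]
It does not depend on the embedding. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X$ be a smooth projective variety of general type over $\Cp$. There exists $\rho>0$ such that no entire curve in $X$ of lower order less than $\rho$ is Zariski dense.
\end{theorem}

Applying the theorem to the Zariski closure of a curve gives a statement in the form predicted by Lang.

\begin{corollary}\label{cor:main}
The Zariski closure of an entire curve of lower order zero in a projective variety over $\Cp$ is never of general type. Hence, by the geometric Lang theorem, all such curves on a smooth projective variety of general type lie in one proper closed subset.
\end{corollary}

\begin{remark}
\begin{enumerate}
\item The theorem covers every curve with $T_f(r)=O((\log r)^A)$, for example those built from $q$-series such as $\sum q^{j^2}z^j$. The Taylor coefficients of $f$ may generate a dense subfield of $\Cp$.
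\item We do not prove the full conjecture over $\Cp$. The growth hypothesis is used only in Section \ref{sec:main}, and we do not know how to remove it.
\item The result of \cite{OAI} is used only for the second sentence of Corollary \ref{cor:main}.
\end{enumerate}
\end{remark}

\subsection{Other results}
Theorem \ref{thm:main} follows from a Schwarz lemma which needs no positivity of the canonical bundle. Let $\Qur$ be the completed maximal unramified extension of $\mathbb{Q}_p$, and let $K$ be a finite extension of it. Let $Y/K$ be smooth, projective and geometrically connected of dimension $n\ge1$. Fix a divisor $H$ such that $H_1=H+K_Y$ and $H_2=H$ are very ample, and an integer $q\ge 1$.

A \emph{disc} over a finite extension $L/K$ is an analytic map $g$ from the closed unit disc over $L$ to $Y$. In the embedding given by $H_a$, it is a tuple $g^a$ of elements of $L\langle z\rangle$ without common zeros. Using the Gauss norm, put $T_a(g)=\log(\|g^a\|/|g^a(0)|)$. Given $\eta>0$, call $g$ \emph{$T$-admissible} if
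\[\max(T_1(g),T_2(g))\le T\le qT_1(g)-(q+1)T_2(g)\quad\text{and}\quad[L:\Qur]\le e^{\eta T}.\]
The difference on the right of the first condition is the characteristic of $g$ for the line bundle $\cL=\cO(qK_Y-H)$.

\begin{theorem}\label{thm:schwarz}
There exist $\eta>0$ and $b\ge1$ with the following property. Let $\sigma_1,\dots,\sigma_\nu$ be a basis of $H^0(Y,bH)$. If $T$ is large enough, then any $T$-admissible discs $g_1,\dots,g_\nu$ satisfy
\[\big\|\det\big(\sigma_i(g_j(0))\big)\big\|\le e^{-T/2}.\]
Any larger $b$ works as well.
\end{theorem}

In other words, the centers of all $T$-admissible discs lie exponentially close to one hypersurface of bounded degree.

\subsection{Outline of proof}
Let $B$ be the quotient of $B_{\mathrm{dR}}^+$ by $\xi^{k+1}$, where $\xi$ is a uniformizer. A finite extension of $\Qur$ embeds in $B$, with distortion polynomial in its degree. An admissible disc therefore lifts to $B$ with little loss. We expand coordinates of the lift as $\sum[u_i]\xi^i$ and treat the digits $u_i$ as jets. Under a change of coordinates they transform, up to terms of lower weight, like $k$ tangent vectors. These terms are not algebraic, but we approximate them by algebraic functions with controlled poles. We use only two charts, so the approximation has no cocycle condition to satisfy.

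A Morse inequality now gives an algebraic function $\Phi$ of the digits with values in $\cL^{-1}$. By the maximum principle, $\Phi$ is very small near the center of each admissible disc. The digits depend on choices of $p$-power roots, and a new choice of roots for one digit translates the next. Since $\Phi$ is small for every choice, we can eliminate the digits one at a time. What remains is a polynomial of bounded degree on $Y$, and this proves Theorem \ref{thm:schwarz}.

An entire curve over $\Cp$ need not be defined over a finite extension. However, its restriction to a large disc is modelled by a solution of a finite system of polynomial equations. When the order is small, the number of unknowns is small compared with $T$. B\'ezout's theorem then gives another solution over a field of degree at most $e^{\eta T}$, and Theorem \ref{thm:schwarz} applies to it.

\subsection{Previous work}
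Berkovich (\cite{Ber}) treated non-archimedean analytic maps into curves, and Cherry (\cite{Cherry}) treated subvarieties of abelian varieties. Cherry--Ru (\cite{CR}) introduced jet differentials to the subject. For the non-archimedean forms of the conjecture and further cases, see \cite{JV} and \cite{Morrow}. These results hold for curves of any order, but for special classes of varieties.

The closest earlier work is \cite{OAI}, which we know through the accounts in \cite{GHX} and \cite{GHX2}. It confines algebraic curves of low genus to hypersurfaces of bounded degree using Witt vector jets, a tool that goes back to Buium (\cite{Buium}). Our digits are a characteristic zero analogue of these jets. The averaging which makes the canonical class appear in Section \ref{sec:aux} is due to Demailly (\cite{Dem}); algebraic versions are in \cite{Cad} and \cite{OAI}. The translation of digits used in Section \ref{sec:zero} is the cocycle of the Faltings extension (\cite{Fal}), and the estimates there are variants of those for Tate's normalized traces (\cite{Tate}). The finite model in Section \ref{sec:main} is adapted from Drinfeld's model of arc spaces (\cite{Dri}).

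\subsection{Organization of the paper}
Section \ref{sec:setup} fixes the two charts, and Section \ref{sec:digits} compares their digits. We construct $\Phi$ in Section \ref{sec:aux} and prove that it is small in Section \ref{sec:small}. Section \ref{sec:zero} eliminates the digits. Theorem \ref{thm:schwarz} is proved in Section \ref{sec:schwarz}, and Theorem \ref{thm:main} in Section \ref{sec:main}.

\section{Notation and setup}\label{sec:setup}

\subsection{Two generic charts}
Embed $Y$ in $\PP^N\times\PP^N$ by $(H_1,H_2)$, and let $\cC\subset\A^{N+1}\times\A^{N+1}$ be the cone over it. Sections of $a_1H_1+a_2H_2$ are normed by evaluating them at points $(g^1,g^2)\in\cC$ with $|g^1|=|g^2|=1$.

Let $\Omega\supset\Cp$ be a complete algebraically closed field whose residue field has infinite transcendence degree, with $|p|=1/p$. Take sections $\ell_0,\dots,\ell_n$ of $H$ and $\sigma$ of $mH-K_Y$, for $m$ large, with indeterminate coefficients $\alpha$. Let $\mathrm{Jac}$ be the Jacobian of the $\ell_j$, a section of $K_Y+(n+1)H$, and write
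\[s=\ell_0\,\sigma\,\mathrm{Jac}=\sum_\mu\alpha^\mu s^{(\mu)}.\]
The $s^{(\mu)}$ are homogeneous polynomials over $K$ without common zeros on $Y$. So $\max_\mu\|s^{(\mu)}\|\ge c_1$ on $Y(\Omega)$, for some $c_1\in|K^\times|$.

Specialize $\alpha$ to two tuples $\alpha_1,\alpha_2$ in $\cO_\Omega$ whose residues are jointly algebraically independent. Over $K'=K(\alpha_1,\alpha_2)$ we get sections $s_1,s_2$ and affine open sets $U_a=\{s_a\ne0\}$. The ratios $\ell_j/\ell_0$ give \'etale coordinates $x:U_1\to\A^n$ and $y:U_2\to\A^n$. The map $x$ extends to a finite map $Y\to\PP^n$ of degree $d=H^n$, and $\cL$ is trivial on each $U_a$. Put
\[U=U_1\cap U_2,\qquad W_a=\{\|s_a\|\ge c_1\}\subset Y(\Omega),\qquad W=W_1\cap W_2.\]
Regular functions on $U$ are bounded on $W$.

\begin{lemma}\label{lem:charts}
Every disc $g$ maps $\cO_\Omega$ into $W_1\cup W_2$. Moreover $g(z)\in W$ for $z=0$ and for all $z$ outside finitely many residue discs.
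\end{lemma}
\begin{proof}
Let $\kappa$ be the residue field of $\Cp(z)$. It has transcendence degree at most one over $\overline{\mathbb{F}}_p$. We have $\|s_a\|=\max_\mu\|s^{(\mu)}\|$ at $g(z)$ unless the residues $\bar\alpha_a$ are algebraically dependent over $\kappa$. In that case $\kappa$ is transcendental over $\overline{\mathbb{F}}_p$ and algebraic over $\overline{\mathbb{F}}_p(\bar\alpha_a)$. This cannot happen for both values of $a$, and it cannot happen for $z=0$. Finally, the Gauss norm of $s_a(g^2)$ is the maximum of those of the $s^{(\mu)}(g^2)$, which gives the last claim.
\end{proof}

\subsection{General conventions}
A \emph{point} of an $\Omega$-algebra is an $\Omega$-homomorphism to $\Omega$. A \emph{seminorm} is multiplicative, ultrametric, and at most $1$ on $\cO_\Omega$. It is \emph{geometric} if it is trivial on $\Omega^\times$. The \emph{absolute integral closure} of a domain is its integral closure in an algebraic closure of its fraction field. A \emph{root system} of $a$ is a compatible sequence $(a^{1/p^j})_j$, and we denote it by the same letter.

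In Sections \ref{sec:digits}--\ref{sec:schwarz}, constants may depend on $Y,H,q$, the charts and the integer $k$ below. Unless we say otherwise, they do not depend on $T$, on a disc, or on the precision $\delta$. The letter $C$ denotes such a constant.

\section{Digits in $B_{\mathrm{dR}}^+$}\label{sec:digits}

\subsection{The norm}
Fix $k\ge1$. Let $\theta:B_{\mathrm{dR}}^+\to\Omega$ be Fontaine's map for the field $\Omega$ (\cite{Fon}), and put $B=B_{\mathrm{dR}}^+/(\ker\theta)^{k+1}$. A root system $a$ in $\Omega$ has a Teichm\"uller lift $[a]\in B$. Fix a root system of $p$ and set $\xi=1-[p]/p$. Every element of $B$ has an expansion
\[\sum_{i=0}^k[a_i]\xi^i.\]
The \emph{digit} $a_i$ is determined once roots of the earlier digits are chosen, and its own roots may be chosen freely.

Consider the subring $A=A_{\mathrm{inf}}[\xi]$ of $B$. The kernel of $\theta$ on $A_{\mathrm{inf}}$ is generated by $p\xi$, so $A\cap\xi B=\xi A$. Hence an element lies in $[a]A$ if and only if all its digits have absolute value at most $|a|$. Thus $\|\sum[a_i]\xi^i\|=\max|a_i|$ is well defined. It is a complete, submultiplicative, ultrametric norm, and $\|m\|\le|m|$ for $m\in\mathbb{Z}$. The same applies modulo any power of $\xi$.

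Finite extensions of $\Qur$ embed canonically in $B$. We also embed $K'$, by $\alpha_a\mapsto[\alpha_a]$. The following estimate is standard in spirit (compare \cite{Col}).

\begin{lemma}\label{lem:different}
If $[L:\Qur]=D$, then $\|a\|\le(pD)^{2k+1}|a|$ for all $a\in L$.
\end{lemma}
\begin{proof}
Let $\pi$ be a uniformizer, $E$ its Eisenstein polynomial, and $\gamma=E'(\pi)$. The terms of $E'(\pi)$ have distinct valuations, so $|\gamma|\ge1/(pD)$. Put $\xi'=\xi/[\gamma]^2$ and $A'=A[\xi']$. Then $E([\pi])\in[\gamma]^2\xi'A'$ and $E'([\pi])\in[\gamma](1+\xi'A')$. By Newton's method, the root of $E$ in $B$ lifting $\pi$ lies in $A'$. So $\cO_L\subset A'$, where the norm is at most $|\gamma|^{-2k}$. Now scale by powers of $p$.
\end{proof}

\subsection{Carrying}
Let $R$ be an absolutely integrally closed domain over $\Omega$. An \emph{expression} over $R$ is a finite formal sum $\sum_j[a_j]\xi^{i_j}$, where the $a_j$ are root systems in $R$ and $0\le i_j\le k$. We call $a_j$ a \emph{term} of \emph{level} $i_j$. Expressions can be added, multiplied, and multiplied by elements of $B$ written in digits. They take a value in $B$ at each point of $R$. An element $c$ is \emph{dominated} by $a_1,\dots,a_r$ if $|c|\le\max|a_j|$ for every seminorm on $R$.

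\begin{lemma}\label{lem:carry}
Given an expression and $\delta>0$, there is an expression $\sum_{i=0}^k[c_i]\xi^i$ with the following properties.
\begin{enumerate}
\item At every point, the two values differ by at most $\delta\max_j|a_j|$.
\item The element $c_i$ is the sum of the terms of level $i$ and a \emph{carry}. The carry is dominated by the terms of level less than $i$, and is integral over the $\Omega$-algebra they generate.
\end{enumerate}
\end{lemma}
We call this a \emph{normal form} of precision $\delta$.
\begin{proof}
Working level by level, it suffices to treat $\sum[a_j]$. Let $c=\sum a_j$, and denote $p^N$-th roots by primes. Put $w=c'-\sum a_j'$. By the multinomial theorem, $w^{p^N}$ is dominated by the $pa_j$. At any point, $\beta=\sum[a_j']+[w]$ is congruent to $[c']$ modulo $\xi$. As $|\binom{p^N}{l}|\le kp^{-N}$ for $1\le l\le k$, we get $\|\beta^{p^N}-[c]\|\le kp^{-N}\max|a_j|$. On the other hand,
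\[\beta^{p^N}=\sum[a_j]+[w^{p^N}]+\sum_\mu pn_\mu[\mu],\]
where $n_\mu\in\mathbb{Z}$ and $\mu$ runs over monomials of degree $p^N$ in $w$ and the $a'_j$. Write the constants in digits and take $N$ large. Up to an acceptable error, $\sum[a_j]$ is then $[c]$ plus an expression whose terms are dominated by the $pa_j$. The level zero terms of this expression sum to $0$. Repeat the procedure with these terms, now with $c=0$. Each round gains a factor $p$, so eventually we may discard them.
\end{proof}

\subsection{Change of chart}
Let $u=(u_1,\dots,u_k)$, where each $u_i$ is an $n$-tuple of variables. Fix an algebraic closure $\bar F$ of $F_0=\Omega(Y)(u)$. Let $R_i\subset\bar F$ be the absolute integral closure of $\cO(U_\Omega)[u_1,\dots,u_i]$, and $R=R_k$. Put $u_0=x$ and $v_0=y$, and fix root systems of $v_0$ and of all the $u_i$. Let $J=\partial y/\partial x$ and $w_i=2i-1$.

For $i\geq1$ we regard $u_i$ as a tangent vector to $Y$, using the frame $\partial/\partial x$. The tuples $h_i,v_i$ below are tangent vectors using $\partial/\partial y$. A geometric seminorm on $R$ has a center on $Y$, and frames at the center give norms $\|\cdot\|$ on vector bundles. We write $\kappa=\|s_1s_2\|^{-1}\ge1$.

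\begin{proposition}\label{prop:chart}
There is an integer $c$, independent of $k$, with the following property. For all $T$ and $\delta>0$, there are $h_i\in R_{i-1}^n$ and root systems of $v_i=Ju_i+h_i$, for $1\le i\le k$, such that:
\begin{enumerate}
\item For a geometric seminorm, if $\lambda\ge\kappa^c$ and $\|u_j\|\le\lambda^{w_j}$ for $1\le j<i$, then $\|h_i\|\le\kappa^c\lambda^{w_i-1}$.
\item Take a point of $R$ above $P\in W$ at which $|u|\le e^T$. Let $\tilde P\in U(B)$ be the lift of $P$ with $x(\tilde P)=\sum_{i=0}^k[u_i]\xi^i$. Then $\|y(\tilde P)-\sum_{i=0}^k[v_i]\xi^i\|\le\delta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Embed $U$ in an affine space over $K'$ by coordinates $(x,x')$, where $x'$ includes $y$. Since $x$ is \'etale, there is a tuple $G$ of polynomials vanishing on $U$ such that $\partial G/\partial x'$ is the identity matrix on $U$. Write $\tilde P=([x]+X,[x']+Z)$, where $X=\sum_{i\ge1}[u_i]\xi^i$. Taylor's formula gives
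\begin{equation}\label{eq:Z}
Z=-G-(\partial_{x'}G-1)Z-(\partial_xG)X-(\text{terms of degree}\ge2\text{ in }X,Z),
\end{equation}
with coefficients evaluated at $([x],[x'])$. Replace each coefficient by a normal form over $R_0$. Those of $G$ and $\partial_{x'}G-1$ have no level zero term, and the level zero term of $-\partial_xG$ is $\partial x'/\partial x$. Starting from $Z=0$, each iteration of \eqref{eq:Z} gains a power of $\xi$. Iterate $k$ times, and let $\sum_{i\ge1}[v_i]\xi^i$ be a normal form of the $y$-components of the result. All terms are bounded at the points in (2), independently of the precision. So (2) holds if the normal forms are precise enough.

The terms of level at most $i$ lie in $R_{i-1}$, except for those of level $i$ which add up to $Ju_i$. Hence $h_i=v_i-Ju_i$ lies in $R_{i-1}^n$.

For (1), we may therefore assume that $\|u_j\|\le\lambda^{w_j}$ for all $j\geq 1$. There is a $c_0$, independent of $k$, such that $\mu=\kappa^{c_0}$ bounds the monomials in $G$ and its derivatives, and bounds the changes of frame. Define the size of an expression as $\max_j|a_j|\lambda^{-2i_j}$. It is submultiplicative and does not increase on passing to a normal form. The coefficients in \eqref{eq:Z} have size at most $\mu$, and their parts of positive level have size at most $\mu/\lambda^2$. Also $X$ has size at most $\mu/\lambda$. If $\lambda\ge\mu^3$, then by induction every iterate $Z$ has size at most $\mu^2/\lambda$, and its part other than $[\partial x'/\partial x]X$ has size at most $\mu^5/\lambda^2$. So the level $i$ terms in $h_i$ are at most $\mu^5\lambda^{2i-2}$, and the carry is at most $\mu^2\lambda^{2i-3}$. We may take $c=6c_0$.
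\end{proof}

\section{The auxiliary function}\label{sec:aux}
Say that $a\in\bar F$ has \emph{degree at most $b$} if $|a|\le\max(1,|x|,|u|)^b$ for all geometric absolute values of $\bar F$. The $l$-th coefficient of its minimal polynomial over $\Omega(x,u)$ is then a polynomial of degree at most $bl$. Let $\|a\|$ be the maximum of $|a|$ over the extensions of the Gauss norm of $\Omega(x,u)$. It follows that
\begin{equation}\label{eq:growth}
|a|\le\|a\|\max(1,|x|,|u|)^b\quad\text{at every point of }R.
\end{equation}

\begin{proposition}\label{prop:aux}
There are integers $k,b_0\geq1$ and a frame $\omega$ of $\cL$ on $U$ with the following property. For any $h_i\in R_{i-1}^n$ satisfying Proposition \ref{prop:chart}(1), there is $\Psi\in R$ of degree at most $b_0$ with $\|\Psi\|=1$, such that the section $\Phi=\Psi/\omega$ of $\cL^{-1}$ is integral over $\cO(U_{1,\Omega})[u]$ in a frame on $U_1$, and integral over $\cO(U_{2,\Omega})[v_1,\dots,v_k]$ in a frame on $U_2$.
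\end{proposition}
\begin{proof}
Choose a smooth projective modification $Y'\to Y_\Omega$ on which $(s_1,s_2)$ is the ideal of a divisor $E$, and on which the pullback of the cotangent bundle $\cT_Y^\vee$ is filtered with line bundle quotients $L_1,\dots,L_n$. The open sets $U_a'$ where $s_a$ generates this ideal cover $Y'$. Let $\varpi$ be a local equation of $E'=2cE$. Then $|\varpi|\geq\kappa^{-c}$, with equality for seminorms centered in $U'_1\cap U'_2$. Choose an ample $\mathbb{Q}$-divisor $H'$ on $Y'$ such that a multiple of $H/q-H'$ is effective. None of this depends on $k$.

\step{1} We construct a graded sheaf of algebras $\cA=\bigoplus\cA_m$ on $Y'$.

Let $F/F_0$ be a finite extension containing the $h_i$, and $t$ a variable of degree one. Write $u_i$ and $v_i$ in local frames of $\cT_Y$. Let $\cA$ be the integral closure in $F(t)$ of
\[\cO[t/\varpi,\ t^{w_i}u_i]\ \text{ on }U_1',\qquad\cO[t/\varpi,\ t^{w_i}v_i]\ \text{ on }U_2'.\]
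To compare these on the overlap, take a geometric absolute value with $\lambda=|t|^{-1}\ge|\varpi|^{-1}$. By Proposition \ref{prop:chart}(1) and induction, we have $\|u_i\|\le\lambda^{w_i}$ for all $i$ if and only if $\|v_i\|\le\lambda^{w_i}$ for all $i$. In that case $\|t^{w_i}h_i\|\le|t/\varpi|$. So the integral closures agree, and the tangent vectors $t^{w_i}u_i$ and $t^{w_i}v_i$ are congruent modulo $t/\varpi$.

Thus $\bar\cA=\cA/(t/\varpi)$ is a finite graded module, of generic rank $[F:F_0]$, over $\cG=\mathrm{Sym}((\cT_Y^\vee)^{\oplus k})$. Here the $i$-th summand has degree $w_i$. We have exact sequences
\[0\to\cA_{m-1}(E')\to\cA_m\to\bar\cA_m\to0.\]

\step{2} We reduce to line bundles.

Put $\beta=\frac1{nk+1}\sum_{i=1}^k1/w_i$ and $M_m=m\beta(H'-K_Y)$, for $m$ sufficiently divisible. The function $\chi_1=h^0-h^1$ is superadditive in short exact sequences. A homogeneous basis of $\bar\cA$ at the generic point gives a submodule which is a direct sum of copies of $\cG$, each with a fixed shift and twist. The quotient is supported in dimension less than $n+nk$. Summed over all degrees up to $m$, its contribution to $\chi_1(\cA_m\otimes M_m)$ is therefore $O(m^{n+nk-1})$.

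Up to the fixed shift and twist, each copy of $\cG$ contributes the line bundles
\[m\beta H'+\sum_{j=1}^n\Big(\sum_{i=1}^ka_{ij}-m\beta\Big)L_j+a_0E',\qquad a_0+\sum_{i,j}w_ia_{ij}=m,\]
indexed by non-negative integers $a_0,a_{ij}$. Their number is of order $m^{nk}$. Set
\[D=\frac{1}{m\beta}\Big(a_0+\sum_j\Big|\sum_ia_{ij}-m\beta\Big|\Big).\]
There are $D_0,c',c''>0$, independent of $k$, such that for large $m$ we always have $\chi_1\ge-c''(1+D)^n(m\beta)^n$, and $\chi_1\ge c'(m\beta)^n$ when $D\le D_0$. The first is the usual polynomial bound on cohomology. The second follows from Kodaira vanishing and Riemann--Roch.

\step{3} We average.

As $m\to\infty$, the points $(a_0/m,w_ia_{ij}/m)$ equidistribute in the standard simplex. Uniform measure there is the law of $(\mathsf{e}_0,\mathsf{e}_{ij})/\mathsf{s}$, where the $\mathsf{e}$'s are independent exponential variables of mean one and $\mathsf{s}$ is their sum. With $\mathsf{r}=(nk+1)/\mathsf{s}$, we get
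\[D\le n|\mathsf{r}-1|+\frac{\mathsf{r}}{\sum_i1/w_i}\Big(\mathsf{e}_0+\sum_j\Big|\sum_i\frac{\mathsf{e}_{ij}-1}{w_i}\Big|\Big).\]
As $k\to\infty$, all moments of $\mathsf{r}-1$ tend to $0$. The last bracket has bounded moments because $\sum w_i^{-2}<\infty$, whereas $\sum1/w_i$ diverges. So the mean of $D^n$ tends to $0$. For a suitable $k$, independent of the $h_i$, we conclude that $\cA_m\otimes M_m$ has a nonzero section for some $m$.

\step{4} Conclusion.

Multiply this section by a section of $m\beta(H/q-H')$, set $t=1$, and extract a root of order $m\beta/q$. We get a nonzero $\Phi\in\cL^{-1}\otimes\bar F$ with the required integrality, as $U_1$ and $U_2$ are normal. Given a geometric absolute value, extend it by $|t|^{-1}=\lambda=\max(\kappa^c,\|u_i\|^{1/w_i})$. The generators in Step 1 then have absolute value at most $1$, so $\|\Phi\|\le\lambda^{q/\beta}$. In a fixed frame on $U_1$, this gives $|\Phi|\le(\kappa\max(1,|u|))^C$. Let $\ell_0$ be the denominator of $x$, and $l=\deg s_1s_2$. The unit $s_1s_2/\ell_0^{l}$ on $U$ has absolute value $\kappa^{-1}\max(1,|x|)^{l}$. Multiplying the frame by a fixed power of this unit gives $\omega$ and $b_0$. Finally, rescale $\Psi$.
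\end{proof}

We fix $k,b_0,\omega$ from now on.

\section{The auxiliary function on admissible discs}\label{sec:small}
For $\bx\in B^n$, $0\le l\le k$ and $0<\varrho\le1$, let $\Sigma_l(\bx,\varrho)$ be the set of tuples of root systems $(u_0,\dots,u_l)$ in $\Omega$ such that
\[\Big\|\sum_{i\le l}[u_i]\xi^i-\bx\Big\|\le\varrho\quad\text{in }(B/\xi^{l+1})^n.\]
Put $\Lambda=e^{2(k+1)^2\eta T}$. We assume that $\eta$ is so small that $\Lambda^{b_0d}\le e^{T/8}$.

Let $g$ be a $T$-admissible disc over $L$, scaled so that $|g^a(0)|=1$. The embedding $L\subset B$ turns it into a tuple $\tilde g$ over $B\langle z\rangle$. Put $\bx_g=x(\tilde g(0))\in B^n$.

\begin{proposition}\label{prop:small}
There is a constant $c_2$ such that the following holds for large $T$. Let $g$ be $T$-admissible. Then $\|\bx_g\|\le\Lambda$. Let $\delta$ be small enough in terms of $g$ and $T$, and let $\Psi$ be given by Propositions \ref{prop:chart} and \ref{prop:aux}. For each element of $\Sigma_k(\bx_g,e^{-c_2T})$ there is $P\in W$ with $x(P)=u_0$, such that
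\[|\phi_0(\Psi)|\le e^{-T/2}\]
for every point $\phi_0$ of $R$ which lies above $P$ and induces the given root systems.
\end{proposition}
\begin{proof}
\step{1} We move the center of the disc.

Fix finitely many polynomial vector fields over $K$ which are tangent to $\cC$ and span its tangent space wherever $g^1,g^2\ne0$. We may assume that their coefficients lie in the product of the two irrelevant ideals. Since $g(0)\in W$, some $n$ of them, $V_1,\dots,V_n$, satisfy $|\det(V_ix_j)|\ge1/C$ at $g(0)$. For $t\in B^n$ put
\[\tilde g_t=\exp\Big(\sum t_iV_i\Big)\tilde g,\qquad g_t=\theta(\tilde g_t).\]
By Lemma \ref{lem:different}, $\|\tilde g\|\le e^{2T}$. So the terms of degree $j\geq1$ in $t$ have coefficients of norm at most $e^{CjT}$. For a large constant $C'$ and $\|t\|\le e^{-C'T}$, the series converges and $\|\tilde g_t-\tilde g\|\le e^{-T}$. Moreover $|g_t^a(z)-g^a(z)|\le e^{-T}|g^a(z)|$ for every $z\in\cO_\Omega$. Hence $T_a(g_t)=T_a(g)$, and Lemma \ref{lem:charts} holds for $g_t$.

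The linear part of $t\mapsto x(\tilde g_t(0))$ has an inverse of norm at most $e^{CT}$. By the contraction principle, the image of this map contains the ball of radius $e^{-c_2T}$ about $\bx_g$, for a constant $c_2$. Given the root systems, choose $t$ with $x(\tilde g_t(0))=\sum[u_i]\xi^i$. Put $P=g_t(0)$, and let $\phi_0$ be as in the statement.

For the rest of the proof, $O(\cdot)$ may depend on $g$ and $T$, but not on $t$, $\phi_0$ or $\delta$. We write $s_a$ for $s_a(g_t^2)\in\Omega\langle z\rangle$. These two functions have no common zero on the polydisc with coordinates $(z,\theta(t))$. So for each $N$ there is an identity
\begin{equation}\label{eq:bezout}
A_1s_1^N+A_2s_2^N=1,\qquad A_a\in\Omega\langle z\rangle,\quad\|A_a\|=O(1).
\end{equation}

\step{2} We expand the lifted disc.

Let $S$ be the absolute integral closure of $\Omega\langle z\rangle$, and put $S_a=S[1/s_a]$ and $S_{12}=S[1/s_1s_2]$. An element has \emph{bounded poles} if it lies in $(s_1s_2)^{-N}S$ for a constant $N$. Fix a root system of $z$ in $S$, and a point $o$ of $S$ above $z=0$. Remove finitely many residue discs, so that $g(z)\in W$ and $|g^a(z)|=\|g^a\|$ on what remains. The points of $S$ above the remaining set are the \emph{boundary points}. Together with $o$, they are the \emph{test points}.

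At a test point, $\tilde g_t([z])$ gives a point $\tilde P\in U(B)$. By Lemma \ref{lem:different}, we have $\|\tilde g^2_t([z])\|\le\Lambda_0|g^2(z)|$ with $\Lambda_0=(pe^{\eta T})^{2k+1}$. As $\ell_0$ divides $s_1$, we also have $|\ell_0(g_t^2(z))|\ge|g^2(z)|/C$. Inverting $\ell_0$ by a geometric series gives
\begin{equation}\label{eq:bdry}
\|x(\tilde P)\|\le C\Lambda_0^{k+1}\le\Lambda.
\end{equation}
In particular $\|\bx_g\|\le\Lambda$. In the same way, every regular function on $U$ is $O(1)$ at $\tilde P$.

Truncate the series $\ell_j(\tilde g^2_t([z]))$, add the Teichm\"uller lift of the discarded tail of $\ell_j(g_t^2)$, and apply Lemma \ref{lem:carry}. We get arbitrarily precise normal forms over $S$ with level zero term exactly $\ell_j(g_t^2)$. By the same geometric series, $x(\tilde P)$ is approximated at the test points, as closely as we like, by expressions over $S_1$ whose terms have bounded poles. The same is true for $y(\tilde P)$ and $S_2$. Normal forms preserve these properties.

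\step{3} There is a homomorphism $\phi:R\to S_{12}$ extending $g_t^*$, with $o\circ\phi=\phi_0$, such that for each $i$:
\begin{enumerate}
\item[(a)] $\phi(u_i)\in S_1^n$ and $\phi(v_i)\in S_2^n$, with bounded poles;
\item[(b)] $x(\tilde P)\equiv\sum_{j\le i}[\phi(u_j)]\xi^j+O(\delta)$ modulo $\xi^{i+1}$ at the test points.
\end{enumerate}

We define $\phi$ on $R_i$ by induction. It suffices to define it, compatibly with $\phi_0$, on the normal subring $R_{i-1}[u_i]$ (on $\cO(U_\Omega)$ if $i=0$). Indeed, it then extends to some $\phi':R_i\to S_{12}$. The points $o\circ\phi'$ and $\phi_0$ differ by an automorphism of $R_i$ over this subring (\cite[V, \S2.3]{Bou}), and we compose $\phi'$ with it. This settles $i=0$.

Let $i\ge1$. Take a normal form of $x(\tilde P)-\sum_{j<i}[\phi(u_j)]\xi^j$, using Step 2. Its digits of level less than $i$ are $O(\delta)$ at the test points. So its $i$-th digit $u'\in S_1^n$ has bounded poles and satisfies
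\[x(\tilde P)\equiv\sum_{j<i}[\phi(u_j)]\xi^j+u'\xi^i+O(\delta)\pmod{\xi^{i+1}}.\]
By \eqref{eq:bdry}, these digits are at most $\Lambda\le e^T$. Proposition \ref{prop:chart}(2), with the later $u_j$ set to zero, and Taylor's formula at $\tilde P$ give
\[y(\tilde P)\equiv\sum_{j<i}[\phi(v_j)]\xi^j+(Ju'+\phi(h_i))\xi^i+O(\delta)\pmod{\xi^{i+1}}.\]
Here $J$ stands for $\phi(J)$. Now take a normal form of $y(\tilde P)-\sum_{j<i}[\phi(v_j)]\xi^j$ over $S_2$. Its $i$-th digit $v'\in S_2^n$ has bounded poles, and $\epsilon=Ju'+\phi(h_i)-v'$ is $O(\delta)$ at the test points.

Apply Proposition \ref{prop:chart}(1) to the orders of vanishing at points of $S$. It shows that $\phi(h_i)$ has bounded poles. So $\epsilon$ and $J^{-1}\epsilon$ lie in $(s_1s_2)^{-N}S^n$ for a constant $N$. Using \eqref{eq:bezout}, put
\[u''=u'-A_2s_2^NJ^{-1}\epsilon\in S_1^n.\qquad\text{Then}\qquad Ju''+\phi(h_i)=v'+A_1s_1^N\epsilon\in S_2^n.\]
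At $o$ we have $x(\tilde P)=\sum[\phi_0(u_j)]\xi^j$, so $a=\phi_0(u_i)-o(u'')$ is $O(\delta)$. Define
\[\phi(u_i)=u''+a\,(s_1/s_1(0))^N,\]
with $N$ also so large that $s_1^NJ$ has entries in $S_2$. Both corrections are $O(\delta)$ at the test points, so (a) and (b) hold.

\step{4} We apply the maximum principle.

The homogeneous coordinates of $g_t$ trivialize $g_t^*\cL$, so $\phi(\Phi)$ is given by a function $\Phi_t\in S_{12}$. By (a) and Proposition \ref{prop:aux}, it lies in $S_1\cap S_2=S$. Hence $|\Phi_t(o)|$ is at most the supremum of $|\Phi_t|$ over the boundary points. The norm of the section is $|\Phi_t|\,|g^1|^q|g^2|^{-q-1}$, and above $W$ this agrees with $|\Psi|$ up to a constant factor. At boundary points $|\phi(\Psi)|\le\Lambda^{b_0}$, by (b), \eqref{eq:bdry} and \eqref{eq:growth}. Therefore
\[|\phi_0(\Psi)|\le C\,e^{-qT_1(g)+(q+1)T_2(g)}\Lambda^{b_0}\le Ce^{-T}\Lambda^{b_0}\le e^{-T/2}.\qedhere\]
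\end{proof}

\section{From digits to points}\label{sec:zero}
Let $\cP_l=\Omega[u_0^{1/p^\infty},\dots,u_l^{1/p^\infty}]$, with its Gauss norm and total degree. Our aim here is the following zero estimate. The point is that it is uniform in the set $\mathcal X$ and in the denominators of the exponents.

\begin{proposition}\label{prop:zero}
Given $k,b_1,c_2$, there is $b$ such that the following holds for small $\eta$ and large $T$. Let $\mathcal X\subset B^n$ consist of elements of norm at most $\Lambda$. Suppose that for some integer $m\ge1$ there is $P\in\cP_k$, of norm $1$ and degree at most $b_1m$, with $|P|\le e^{-mT/4}$ on $\Sigma_k(\bx,e^{-c_2T})$ for all $\bx\in\mathcal X$. Then there is $Q\in\Omega[x]$, of norm $1$ and degree at most $b$, with $|Q(\theta(\bx))|\le e^{-T}$ for all $\bx\in\mathcal X$.
\end{proposition}

We need an estimate in one variable $w$.

\begin{lemma}\label{lem:trace}
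Let $P=\sum_{0\le i<1}w^iQ_i(w)$, where $i\in\mathbb{Z}[1/p]$ and the $Q_i$ are polynomials. Suppose that $|P|\le1$ at all root systems of all points of the disc $|w-a|\le\varrho$, where $\varrho\le1$. Then $|Q_i|\le\max(1,|a|)/\varrho$ on this disc.
\end{lemma}
\begin{proof}
If $|a|\le\varrho$, the monomials are orthogonal and the claim is clear. Otherwise we rescale to $a=1$ and $\varrho<1$, and induct on the denominators of the exponents. The preimage of the disc under $w'\mapsto w'^p$ is a union of discs of radius $\varrho'=\min(p\varrho,\varrho^{1/p})$. By induction, the components of $P$ with respect to $w'$ are at most $1/\varrho'$ on these discs. Write such a component as $\sum_{j<p}w'^jQ'_j(w'^p)$. We must show that $|Q'_j|\le1/\varrho$.

If $\varrho'=p\varrho$, average over the $p$-th roots of unity. Otherwise the preimage is one disc, on which the functions $(w'-1)^j(w'^p-1)^l$ with $j<p$ are orthogonal. This gives $|Q'_j|\le\varrho'^{\,1-p}/\varrho'=1/\varrho$.
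\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:zero}]
Let $\Sigma_l$ be the union of the sets $\Sigma_l(\bx,e^{-c_2T})$. All digits there are at most $\Lambda$. Call $P\in\cP_l$ \emph{small} if it has norm $1$ and degree at most $C$, and $|P|\le e^{-T/C}$ on $\Sigma_l$, for a constant $C$ depending only on $n,p,k,b_1,c_2$. We will pass from one small element to another a bounded number of times. Each passage asks that $\eta$ be small and $T$ large in terms of these constants.

\step{1} There is a small element of $\cP_k$.

Homogenize $P$ to degree $b_1m$. By Scholze's approximation lemma (\cite[Lemma 6.5]{Sch}), for each $\delta'>0$ there is a homogeneous element $P^\flat$ of the tilt, of the same degree, with
\[\max(|P|,\delta')=\max(|(P^\flat)^\sharp|,\delta')\]
on the perfectoid unit polydisc. Take $\delta'$ very small and $p^j\le m<p^{j+1}$. Then $((P^\flat)^{1/p^j})^\sharp$ is homogeneous of degree at most $pb_1$ and has norm $1$. By homogeneity it is at most $e^{-T/4}$ on $\Sigma_k$. Dehomogenize it, and truncate it to a finite sum.

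\step{2} A small element of $\cP_l$ yields one which is a polynomial in $u_l$.

Write $P=\sum_{i\in[0,1)^n}u_l^iQ_i$ with $Q_i\in\cP_{l-1}[u_l]$, where $\cP_{-1}=\Omega$. For fixed $\bx$ and fixed earlier root systems, $u_l$ ranges over all root systems of all points of a polydisc of radius $e^{-c_2T}$. Lemma \ref{lem:trace}, applied in each variable, gives
\[\sup_{\Sigma_l}|Q_i|\le e^{n(c_2+1)T}\sup_{\Sigma_l}|P|.\]
We first replace $P$ by a bounded power, so that the right side is at most $e^{-T}$. One of the $Q_i$ has norm $1$. When $l=0$, it is the polynomial $Q$ that we want.

\step{3} For $l\ge1$, a small element of $\cP_{l-1}[u_l]$ yields a small element of $\cP_{l-1}$.

Let $\zeta=(1,\zeta_p,\zeta_{p^2},\dots)$ be a system of primitive roots of unity. Then $[\zeta]\equiv1+\tau\xi$ modulo $\xi^2$, with $0<|\tau|\le1$. Let $\gamma_j$ multiply the root system $u_{l-1,j}$ by $\zeta$, and replace $u_{l,j}$ by $u_{l,j}-\tau u_{l-1,j}$. This automorphism preserves degrees, norms and $\Sigma_l$.

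Suppose that $|P|\le e^{-aT}$ on $\Sigma_l$. Let $Au_l^\mu$ be the leading term of $P$ in the graded lexicographic order, with $A\in\cP_{l-1}$. If $\mu=0$ we are done, since $\Sigma_l$ surjects onto $\Sigma_{l-1}$. Otherwise we will lower $\mu$, which can only happen a bounded number of times.

If $\|A\|\le e^{-aT/3}$, delete the leading term. The result has norm $1$ and is at most $e^{-aT/4}$ on $\Sigma_l$.

If $\|A\|>e^{-aT/3}$, pick $j$ with $\mu_j>0$, and put
\[P'=\gamma_j(A)P-A\gamma_j(P).\]
This has a lower leading monomial and at most twice the degree, and $|P'|\le\Lambda^Ce^{-aT}$ on $\Sigma_l$. Let $A'$ be the coefficient of $u_l^\mu/u_{l,j}$ in $P$. The coefficient of this monomial in $P'$ is
\[A\gamma_j(A)\big(A'/A-\gamma_j(A'/A)+\mu_j\tau u_{l-1,j}\big).\]
The field $\Frac\cP_{l-1}$ is the orthogonal direct sum of the eigenspaces of $\gamma_j$, which are the multiples of the fixed field by $u_{l-1,j}^i$ for $0\le i<1$. The invariant component of the bracket is $\mu_j\tau u_{l-1,j}$. Hence $\|P'\|\ge|\mu_j\tau|e^{-2aT/3}$. After scaling to norm $1$, we have $|P'|\le e^{-aT/4}$ on $\Sigma_l$.

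Alternating Steps 2 and 3 from $l=k$ down to $l=0$ proves the proposition.
\end{proof}

\section{Proof of the Schwarz lemma}\label{sec:schwarz}
It remains to descend $\Psi$ from $\bar F$ to $\cP_k$. Let $F_\infty$ be the compositum of $F_0$ and $\Frac\cP_k$. The $x_j$ have simple zeros along distinct divisors of $Y$, so these two fields are linearly disjoint over $\Omega(x,u)$. In particular $[F_\infty:\Frac\cP_k]=d$. The Gauss norm of $\Omega(x,u)$ extends uniquely to $\Frac\cP_k$, and so in at most $d$ ways to $F_\infty$.

\begin{lemma}\label{lem:izumi}
If $a\in F_\infty^\times$ has degree at most $m$, then its absolute values for any two of these extensions differ by a factor of at most $C^m$.
\end{lemma}
\begin{proof}
For some $j$, the extensions have distinct restrictions to $F_j=F_0(x^{1/p^j},u^{1/p^j})$. Each is then fixed by $\mathrm{Gal}(F_\infty/F_j)$. Taking a norm, we may assume that $a\in F_j$.

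View $F_j$ as the function field of a curve over the field generated by the $p^j$-th roots of all variables other than $x_1$, with its Gauss norm. The curve is geometrically irreducible, by Bertini's theorem and because $x_1$ has a simple zero. Over the completed algebraic closure of the base, our two absolute values lift to points of type 2 of the Berkovich curve. They are joined by a path of finite length. The slopes of $\log|a|$ along this path are bounded by the number of poles of $a$, which is at most $Cm$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:schwarz}]
Take $b$ and $\eta$ from Proposition \ref{prop:zero}, with $b_1=b_0d$. Given the discs $g_1,\dots,g_\nu$, choose $\delta$ small enough for all of them, and construct $\Psi$. Since $\|\Psi\|=1$, for some $m\ge1$ the $m$-th elementary symmetric function $\Psi_m$ of the conjugates of $\Psi$ over $F_\infty$ has $\|\Psi_m\|=1$. Let $P_0\in\cP_k$ be the norm of $\Psi_m$ from $F_\infty$ to $\Frac\cP_k$. It has degree at most $b_1m$, and $\|P_0\|\ge C^{-m}$ by Lemma \ref{lem:izumi}.

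Take an element of $\Sigma_k(\bx_{g_j},e^{-c_2T})$, and let $P\in W$ be given by Proposition \ref{prop:small}. By linear disjointness, there is a point $\phi_0$ of $R$ above $P$ which induces these root systems. Its composite with any automorphism of $\bar F/F_\infty$ has the same properties. So $|\phi_0(\Psi_m)|\le e^{-mT/2}$. Bounding the other conjugates of $\Psi_m$ by \eqref{eq:growth}, we find
\[|\phi_0(P_0)|\le e^{-mT/2}\Lambda^{b_0dm}\le e^{-mT/4}\|P_0\|.\]
Proposition \ref{prop:zero} now gives $Q$ of norm $1$ and degree at most $b$, with $|Q(x(g_j(0)))|\le e^{-T}$ for all $j$. The section $\ell_0^bQ(x)$ of $bH$ has norm at most $Ce^{-T}$ at each $g_j(0)$, and one of its coordinates in the basis $(\sigma_i)$ is at least $1/C$. So the determinant has norm at most $Ce^{-T}$. This argument applies equally to any larger $b$.
\end{proof}

\section{Entire curves of small order}\label{sec:main}
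In this section we deduce Theorem \ref{thm:main} from Theorem \ref{thm:schwarz}.

\subsection{Points of small degree}
\begin{lemma}\label{lem:point}
Suppose that a system of equations over $K$, of degree at most $d_0$ in $M$ unknowns, has a solution in $\cO_{\Cp}^M$. Then it has a solution in $\cO_L^M$ for an extension $L/K$ of degree at most $d_0^M$.
\end{lemma}
\begin{proof}
Let $V$ be a $K$-irreducible component of the solution set containing the given solution. By B\'ezout's inequality, $\deg V\le d_0^M$. The closure of $V$ in $\A^M_{\cO_K}$ is flat, and its special fiber is non-empty of pure dimension $\dim V$. The residue field is algebraically closed. So we can choose a closed point of the special fiber, and $\dim V$ affine hyperplanes over $\cO_K$ which cut the special fiber in dimension zero there. They cut the closure in dimension one at that point. As $\cO_K$ is henselian, a component through the point is finite over $\cO_K$. Its generic point is integral, and is an isolated point of a linear section of $V$. It therefore has degree at most $\deg V$.
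\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\step{1} We fix the data.

Spread $X$ out and resolve singularities. We obtain $K$ and $Y$ as in Theorem \ref{thm:schwarz}, such that $X\subset Y_{\Cp}$ is the fiber of a $K$-morphism over a $K$-generic point. Thus $K_Y|_X=K_X$, and $X$ lies in no proper $K$-subvariety of $Y$. Choose $H$ as before. Since $K_X$ is big, we can choose $q$ such that $qK_X-H-2H_a$ is effective on $X$ for $a=1,2$. Take $\eta$, $b$ and $\sigma_1,\dots,\sigma_\nu$ from Theorem \ref{thm:schwarz}, with $b$ so large that the $\sigma_i$ are polynomials. From now on $C$ denotes a constant depending only on these data.

Let $f=(f^1,f^2)$ be a Zariski dense entire curve in $X$. Let $T_1(r),T_2(r)$ be its two characteristic functions and $T(r)$ their maximum. A nonzero section of $qK_X-H-2H_a$ pulls back to a nonzero entire function. Comparing its growth with the bound on its norm gives
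\begin{equation}\label{eq:big}
qT_1(r)-(q+1)T_2(r)\ge2T(r)-O(1).
\end{equation}

The union of the $\mathrm{Gal}(\bar K/K)$-conjugates of the image of $f$ is Zariski dense in $Y_{\Cp}$, because its closure is defined over $K$ by the Ax--Sen--Tate theorem. Hence there are conjugates $f_1,\dots,f_\nu$ of translates of $f$ with $\det(\sigma_i(f_j(0)))\ne0$. Scale them so that $|f_j^a(0)|=1$. Their characteristic functions are $T_a(r)+O(1)$.

Let $\lambda\ge p^2$ be a power of $p$, to be chosen independently of $f$, and put $\rho=\log2/\log\lambda$. Suppose that $f$ has lower order less than $\rho$. Then there are arbitrarily large $r\in\lambda^{\mathbb{Z}}$ with $T(\lambda r)\le2T(r)$. Take such an $r$ and put $T=T(r)$. Rescale $z$ so that the disc of radius $r$ becomes the unit disc. Then $|f_j|\le e^{3T}$ on $|z|\le\lambda$.

\step{2} We replace each $f_j$ by finitely many parameters.

The cone $\cC$ is smooth of codimension $2N-n$ at $f_j(0)$. Among fixed generators of its ideal, choose a tuple $G$ of $2N-n$ equations with a maximal Jacobian minor which is nonzero at $f_j(0)$. Let $\Delta$ be the product of this minor and one coordinate from each factor, chosen so that $\Delta(f_j(0))\ne0$. Let $\Pi$ be the polynomial with $\Pi(0)=1$ whose zeros are those of $\Delta(f_j)$ in $|z|\le p$, with multiplicity. By Jensen's formula, $\deg\Pi\le CT/\log\lambda$.

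Let $C_1$ be a large constant, to be fixed in Step 4. Truncate $f_j$, and add the remainder of its tail on Weierstrass division by $z\Pi^2$ in $|z|\le p$. We get a tuple of polynomials $P=(P^1,P^2)$ with
\[\deg P\le\frac{CC_1T}{\log\lambda},\qquad P\equiv f_j\pmod{z\Pi^2},\qquad|P-f_j|\le e^{-2C_1T}\text{ on }|z|\le p.\]
So $P(0)\in\cC$, and there are polynomial identities
\begin{equation}\label{eq:model}
\begin{gathered}
G(P)=z\Pi^2\Theta,\qquad\Delta(P)=\Delta(P(0))\,\Pi\,(1+pz\Xi),\\
\sum_iA_i^aP_i^a+A^a\Pi=1\qquad(a=1,2),
\end{gathered}
\end{equation}
with $\|\Theta\|\le e^{-C_1T}$ and $\|\Xi\|\le1$. The second holds because $\Delta(P)/\Pi$ has no zero in $|z|\le p$. The third holds because $P^a$ agrees with $f_j^a$ at the zeros of $\Pi$. All these polynomials may be taken of degree at most $CC_1T/\log\lambda$.

\step{3} We change the field.

Regard the coefficients of these polynomials, for all $j$ together, as unknowns subject to \eqref{eq:model} and $P(0)\in\cC$. Add unknowns for the inverses of the following nonzero quantities: a largest coefficient of each $P^a$, a largest coordinate of each $P^a(0)$, each $\Delta(P(0))$, and the determinant of the $\sigma_i$ at the $\nu$ points $P(0)$. The equations have degree at most $C$. Rescale each unknown by a power of $p$, so that integrality expresses the bounds on $\Theta$ and $\Xi$, and bounds the other unknowns by their present sizes, rounded up to powers of $p$. (For coefficients of $P^a$ of positive degree, use $\|P^a\|$ as the size; for those of degree zero, use $|P^a(0)|$.)

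Lemma \ref{lem:point} gives a new solution over a field $L$ with
\[\log[L:\Qur]\le CC_1T/\log\lambda+O(1).\]
We keep the same notation for it. It satisfies $\|\Xi\|\le1$ and $\|\Theta\|\le pe^{-C_1T}$. The quantities $\|P^a\|$, $|P^a(0)|$ have changed by a factor of at most $p$, while $|\Delta(P(0))|$ and the determinant have decreased by at most that factor.

\step{4} We correct the polynomials to discs.

By \eqref{eq:model}, $G(P)=\Delta(P)^2\Theta'$ with $\Theta'\in zL\langle z\rangle^{2N-n}$ of norm $O(e^{-C_1T})$. The adjugate of the chosen minor gives a polynomial matrix $M$ with $dG\cdot M=\Delta\cdot\mathrm{id}$. Put
\[g=P+\Delta(P)M(P)w.\]
Then $G(g)=\Delta(P)^2(\Theta'+w+\cdots)$, where the omitted terms have degree at least two in $w$ and coefficients of norm at most $e^{CT}$. Fix $C_1$ large in terms of this $C$. The contraction principle gives a solution $w$ of $G(g)=0$ with $w(0)=0$ and $\|w\|\le\|\Theta'\|$. We also have $\|g-P\|<1/p$, and $\Delta(g)$ is $\Delta(P)$ times a unit.

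Near $g(0)=P(0)\in\cC$, the equations $G$ define $\cC$. So $g$ maps into $\cC$. A common zero of the entries of $g^a$ would be a zero of $\Delta(g)$, and hence of $\Pi$. There $g=P$, which contradicts the last identity in \eqref{eq:model}. Thus $g$ is a disc over $L$.

We have found discs $g_1,\dots,g_\nu$ with $T_a(g_j)=T_a(r)+O(1)$, for which $\|\det(\sigma_i(g_j(0)))\|$ is bounded below independently of $r$. Choose $\lambda$ so that $CC_1/\log\lambda<\eta/2$ in Step 3. This choice does not depend on $f$. By \eqref{eq:big}, the discs are $T'$-admissible for some $T'=T+O(1)$ once $r$ is large. This contradicts Theorem \ref{thm:schwarz}.\qed

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $V$ be the Zariski closure of $f$, and $V'\to V$ a projective resolution. The curve lifts to a Zariski dense entire curve in $V'$. The hyperplane bundle of $V$ pulls back to a big line bundle, so the characteristic of the lift is $O(T_f(r))$. The lift therefore has lower order zero, and $V'$ is not of general type by Theorem \ref{thm:main}. The second claim follows from the geometric Lang theorem, using an abstract isomorphism $\Cp\cong\mathbb{C}$.
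\end{proof}

\end{document}
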